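\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fX}{\mathfrak X}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lim}{Lim}

\title{Einstein's formula and homogenization for moving\\ disordered suspensions at fixed volume fraction}
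\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study many small particles carried by a Stokes flow, in the limit where their number $N$ tends to infinity and their volume fraction $\phi$ stays fixed. The particles have finite strength: their stress exceeds that of the fluid by at most a given constant, which may be arbitrarily large. For spheres that are rigid below this threshold we prove that Einstein's formula $\mu'=\mu(1+\frac52\phi+o(\phi))$ holds locally, in $L^\infty$, on every bounded time interval. No minimal distance and no relation between $\phi$ and $N$ are assumed. If the particles may also creep, however slowly, we obtain the exact limit at every volume fraction, for every stationary ergodic initial arrangement and for all times. The limit is a fluid with memory whose microstructure evolves with the flow. The main tools are a dipole approximation that tolerates close encounters and an Osgood estimate for the Helmholtz projection in Lagrangian coordinates.
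\end{abstract}

\section{Introduction}

Einstein \cite{Ein06} found that rigid spheres which occupy a small fraction $\phi$ of a liquid raise its viscosity $\mu$ to
\begin{equation}\label{eq:einstein}
\mu'=\mu\Big(1+\frac52\phi+o(\phi)\Big).
\end{equation}
His computation concerns a single instant, at which the spheres are far from each other. In this form the formula is now a theorem. Niethammer and Schubert \cite{NS20} proved it on the level of the Stokes equation with variable viscosity, and they stressed that $L^\infty$ estimates of this kind are needed for the time evolution.

In a flowing suspension the positions cannot be prescribed. The particles are carried by the flow that they disturb, they meet, and their arrangement on the microscopic scale changes by order one in unit time. The derivations of \eqref{eq:einstein} for moving particles \cite{HS21,Due23} exclude encounters. They start from well separated particles and require $\phi\log N$ to be small, so that $\phi$ vanishes as $N\to\infty$. For a disordered suspension with fixed $\phi$, two questions remain. Does Einstein's formula stay valid in time? Is there a closed effective equation when $\phi$ is not small?

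The purpose of this article is to answer both questions affirmatively for particles of finite strength. This is a change of the model: we do not treat particles that withstand every load without deforming. In return, we need no separation, no periodicity, no added noise, no smoothing of the transport, and no restriction to short times.

\subsection{Setting of the problem}

Fix $T>0$ and a continuous, divergence-free ambient flow $u^\infty:[0,T]\times\R^3\to\R^3$ such that $\nabla u^\infty$ and $\nabla^2u^\infty$ are bounded. Put $f=-\Delta u^\infty$. This covers linear flows as well as flows driven by a smooth, compactly supported force. Let $\chi(t,\cdot)$ be the characteristic function of the set occupied by the particles, and write $eu=\sym\nabla u$. The fluid has viscosity $1$, and the velocity $u$ of the mixture solves
\begin{align}
-\Div(2eu+\Sigma)+\nabla p&=f,\qquad \Div u=0,\qquad u-u^\infty\to0\ \text{ as }|x|\to\infty,\label{eq:s1}\\
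\Sigma&=\chi\,\cS(eu),\label{eq:s2}\\
\partial_t\chi+u\cdot\nabla\chi&=0,\qquad \chi(0)=\chi_0.\label{eq:s3}
\end{align}
Here $\Sigma$ is the excess stress in the particles. The law $\cS$ maps symmetric trace-free matrices to such matrices. It is monotone, and $|\cS|\le\sigma_*$, where $\sigma_*$ is the \emph{strength} of the particles. The main example is
\begin{equation}\label{eq:law}
\cS_\kappa(E)=\sigma_*\frac{E}{\max(|E|,\kappa)},\qquad \kappa\ge0 .
\end{equation}
For $\kappa=0$ it is understood that $\cS_0(0)$ may be any matrix of norm at most $\sigma_*$. This is Bingham's law \cite{DL76}: a particle is exactly rigid wherever $|\Sigma|<\sigma_*$, and it yields only at the threshold. The problem of \cite{NS20} corresponds to $\sigma_*=\infty$. For $\kappa>0$ one obtains the biviscous law \cite{OT84}, in which a particle below the threshold creeps at a rate smaller than $\kappa$. Approximating rigid bodies by very viscous ones is a standard device, see \cite{SST02}.

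\subsubsection{Heuristics}

A single rigid ball in a linear flow with strain rate $E$ carries the uniform excess stress $5E$. If $\sigma_*>5|E|$, it does not notice that its strength is finite. As long as most particles are round and isolated, the mean excess stress is therefore close to $5\phi\rho\,eu$, where $\phi\rho$ is the local volume fraction. This is \eqref{eq:einstein}. At fixed $\phi$, however, a positive fraction of the particles meets a neighbour in unit time. If they were perfectly rigid, a few of them could form a long chain and carry a macroscopic stress. The bound on $\Sigma$ rules this out.

If $\phi$ is not small, one has to follow the microstructure. Let $\eps$ be its length scale and let $X^\eps(t,a)$ be the position of the material point that starts at $a$. We make the ansatz $X^\eps\approx\bar X(t,a)+\eps\xi(t,a,a/\eps)$, where $\nabla_y\xi(t,a,y)$ is a stationary random field in $y$ with mean zero. This leads to
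\begin{equation}\label{eq:formal}
\begin{gathered}
F=\nabla\bar X+\nabla_y\xi,\qquad \det F=1,\qquad A=\partial_tF\,F^{-1},\qquad \sigma=2\sym A+\chi_0\cS(\sym A)-p\Id,\\
\Div_y(\sigma F^{-T})=0,\qquad -\Div_a\E[\sigma F^{-T}]=f\circ\bar X .
\end{gathered}
\end{equation}
The stress at a material point thus depends on the whole history of its macroscopic deformation.

There is one obstacle to taking \eqref{eq:formal} literally. In a random medium the velocity gradient $A$ cannot be expected to be bounded. We only know that it is exponentially integrable, so $F$ is known to be integrable only for a short time. We therefore let the reference configuration move. Instead of $F$ we keep track of the space of those fields that are gradients in the current configuration.

\section{The main results}

\subsection{Assumptions}

For Einstein's formula we consider, for each $N$, disjoint balls $B_R(c_i^0)\subset B_{R_0}(0)$, $i=1,\dots,N$, with $R=R^N$. Let $\chi_0^N$ be the characteristic function of their union. We assume that, as $N\to\infty$,
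\begin{align}
&\tfrac{4\pi}3NR^3\to\phi>0\quad\text{and}\quad \chi_0^N\rightharpoonup\phi\rho_0\ \text{ weakly* in }L^\infty,\ \text{ where }\rho_0\in W^{1,\infty}(\R^3),\label{a1}\\
&\limsup\frac1N\#\{i:\ |c_i^0-c_j^0|<LR\text{ for some }j\ne i\}\le C_0\phi L^3\quad\text{for all }L\ge1.\label{a2}
\end{align}
Assumption \eqref{a2} says that close pairs are not much more frequent than for independent points. Both assumptions hold almost surely if the centres are drawn independently from a compactly supported Lipschitz density and overlapping balls are discarded.

For homogenization, let $(\Omega,\mathbb P)$ be a standard probability space with a measurable, measure-preserving, ergodic action $(\tau_y)_{y\in\R^3}$. We consider measurable functions $\chi_0^\eps,\chi_0:\R^3\times\Omega\to\{0,1\}$ which vanish for $|a|>R_0$ and satisfy
\begin{equation}\label{a3}
\E\int_{\R^3}|\chi_0^\eps(a,\omega)-\chi_0(a,\tau_{a/\eps}\omega)|\,da\to0\qquad\text{as }\eps\to0 .
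\end{equation}
For example, take a stationary ergodic point process $\{y_n\}$ of finite intensity, and keep each ball $B_\eps(\eps y_n)$ independently with a probability that is a continuous, compactly supported function of its centre. Nothing is assumed about shapes, distances, volume fraction or mixing.

\subsection{Statement of the main results}

Let $X^\infty_t$ be the flow of $u^\infty$. Solutions of \eqref{eq:s1}--\eqref{eq:s3} are defined in Subsection~\ref{ss:weak}, where we show that they exist on $[0,T]$.

\begin{thm}\label{thm:einstein}
Let $\cS=\cS_\kappa$ with $0\le\kappa\le1$ and $\sigma_*>5\|eu^\infty\|_{L^\infty}$. Assume \eqref{a1} and \eqref{a2}, and let $u^N$ be any solution with initial datum $\chi_0^N$. Let $\rho(t)=\rho_0\circ(X_t^\infty)^{-1}$, and let $u_E(t)\in u^\infty(t)+\dot H^1$ solve
\begin{equation}\label{eq:uE}
-\Div\big((2+5\phi\rho)eu_E\big)+\nabla p=f,\qquad\Div u_E=0 .
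\end{equation}
For $q\in(\frac32,\infty]$ and $0<\gamma<\frac13+\frac1q$ there are $C,\phi_0>0$ such that, if $\phi\le\phi_0$, then for all $t\in[0,T]$
\[
\limsup_{N\to\infty}\|u^N(t)-u_E(t)\|_{L^q(\R^3)}\le C\phi\,(\phi^{1/2}+\kappa)^\gamma .
\]
The constants depend only on $q,\gamma,T,u^\infty,\sigma_*,R_0,C_0$ and $\|\rho_0\|_{W^{1,\infty}}$.
\end{thm}

The Einstein correction has size $\phi$. For $\kappa=0$ the error is $o(\phi)$, uniformly on all of $\R^3$, with the limit $N\to\infty$ taken first. Transporting $\rho$ by $u_E$ instead of $u^\infty$ would change $u_E$ only by $O(\phi^2)$.

To state the second result we need some notation. Let $\Phi$ be the Oseen tensor and $K\Sigma=\Phi*\Div\Sigma$, so that \eqref{eq:s1} reads $u=u^\infty+K\Sigma$.

Let $\fX$ be a $\sigma$-finite measure space. A \emph{Riesz projection} is a symmetric $3\times3$ matrix $\Pi=(\Pi_{jk})$ of bounded self-adjoint operators on $L^2(\fX)$ such that
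\begin{equation}\label{eq:riesz}
\Pi_{jk}\Pi_{lm}\text{ is symmetric in }j,k,l,m,\qquad \Pi_{jj}\Pi_{kl}=\Pi_{kl},\qquad \|\Pi_{jk}\Pi_{lm}\|_{L^p\to L^p}\le Cp\quad(2\le p<\infty).
\end{equation}
Repeated indices are summed. Such a $\Pi$ is an orthogonal projection on $L^2(\fX)^3$. For a matrix field $\Sigma$ we write $\Pi\Sigma$ and $\Sigma\Pi$ for the action on columns and on rows, and we set
\[
\cT(\Pi)\Sigma=(\Id-\Pi)\Sigma\Pi .
\]
The model case is the projection $\Pi^{\R^3}=\nabla\Delta^{-1}\Div$ onto gradients, for which $\nabla K\Sigma=-\cT(\Pi^{\R^3})\Sigma$. On $\Omega$ there is the projection $\Pi^\Omega$ onto stationary gradient fields of mean zero. In the spectral calculus of $(\tau_y)$ it has the symbol $k\otimes k/|k|^2$, set to $0$ at $k=0$.

For a time-dependent matrix field $A$ on $\fX$, define $F(t,s)$ pointwise by $\partial_tF(t,s)=A(t)F(t,s)$ and $F(s,s)=\Id$. We say that a family $\Pi(t)$ of Riesz projections, with a common constant in \eqref{eq:riesz}, is \emph{transported by $A$} if for some $h>0$
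\begin{equation}\label{eq:transport}
F(t,s)^TP\in\Ran\Pi(s)\qquad\text{for all }P\in\Ran\Pi(t)\cap L^4\text{ and }|t-s|\le h .
\end{equation}
This is the chain rule for gradients. It determines $\Pi(t)$ from $\Pi(0)$ and $A$, see Lemma~\ref{lem:proj}.

\begin{defi}\label{def:eff}
A solution of the \emph{effective problem} consists of a velocity $\bar u(t,x)$ with flow $\bar X$, a measurable matrix field $A(t,a,\omega)$, and Riesz projections $\Pi'(t)$ on $\R^3\times\Omega$, with the following properties. For almost every $t$, with $\Sigma=\chi_0\cS(\sym A)$,
\begin{align}
\bar u&=u^\infty+K\big((\E\Sigma)\circ\bar X_t^{-1}\big),\label{eq:macro}\\
A&=\nabla\bar u\circ\bar X_t-\cT(\Pi'(t))\Sigma .\label{eq:cell}
\end{align}
Moreover, $\Pi'(0)=\Pi^\Omega$, the family $\Pi'(t)$ is transported by $A$, its trace is $\Pi'_{jj}(t)=\Id-\E$, and it commutes with multiplication by bounded functions of $a$.
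\end{defi}

Equation \eqref{eq:macro} is the Stokes equation with the mean excess stress. Equation \eqref{eq:cell} is the Stokes equation for the infinite random medium attached to the material point $a$, in its current deformed state. By the commutation property, this cell problem does not couple different points $a$. Its only data are $\chi_0(a,\cdot)$ and the history of $\nabla\bar u$ along the trajectory of $a$. Definition~\ref{def:eff} is the form of \eqref{eq:formal} that makes sense for all times.

\begin{thm}\label{thm:hom}
Let $\cS$ be bounded, monotone and Lipschitz continuous, for example $\cS=\cS_\kappa$ with any $\sigma_*>0$ and $\kappa>0$. Assume \eqref{a3}. Then \eqref{eq:s1}--\eqref{eq:s3} with initial datum $\chi_0^\eps$ has a unique solution $u^\eps$, with flow $X^\eps$, and the effective problem has a unique solution on $[0,T]$. As $\eps\to0$,
\begin{gather*}
\E\int_0^T\|u^\eps-\bar u\|_{L^\infty(\R^3)}\,dt\to0,\qquad \sup_{t\le T}\E\|X_t^\eps-\bar X_t\|^2_{L^2(\R^3)}\to0,\\
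\E\int_0^T\!\!\int_{\R^3}\big|\nabla u^\eps(t,X^\eps_t(a))-A(t,a,\tau_{a/\eps}\omega)\big|^2\,da\,dt\to0 .
\end{gather*}
\end{thm}

\begin{rem}
The time $T$ is arbitrary, the limit $\bar u$ is deterministic, and no smoothness of the effective solution is assumed. The last statement shows that $A$ describes the microscopic strain rate in the strong sense.

Our constants depend on $\sigma_*$, and we obtain nothing for $\sigma_*=\infty$. Theorem~\ref{thm:hom} gives no rate and does not cover $\kappa=0$. We expect that the exponent in Theorem~\ref{thm:einstein} is not optimal.
\end{rem}

\subsection{Prior and related results}

For frozen particles, \eqref{eq:einstein} was proved for the dissipation rate of a lattice in \cite{HM12}, and on the level of the equation in \cite{NS20}. The assumptions were relaxed in \cite{HW20,GH21}. Stochastic homogenization at fixed $\phi$ and the expansion of the effective viscosity are treated in \cite{DG21,DG23}. In all these works the distribution of the particles is given.

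The closest results for moving particles are those of H\"ofer and Schubert \cite{HS21}, for sedimenting spheres, and of Duerinckx \cite{Due23}, for non-spherical and active particles. Both treat perfectly rigid particles, and in their regime the error is smaller than ours. Both assume that the minimal distance is comparable to $N^{-1/3}$ and that $\phi\log N$ is small. Theorem~\ref{thm:einstein} removes these two assumptions for particles of finite strength.

Beyond the dilute regime the density alone cannot be expected to satisfy a closed equation, see \cite{BG72,HMS24}. L\'evy and S\'anchez-Palencia \cite{LS83} formally derived a model in which a periodic microstructure is deformed by the flow. In \cite{Due23} the coupling of homogenization with the dynamics of the microstructure is described as a completely open problem. To our knowledge, Theorem~\ref{thm:hom} is the first result of this kind for a random suspension that is transported by its own microscopic velocity field.

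We use several known ideas. The Osgood argument based on the growth of $L^p$ norms is due to Yudovich \cite{Yud63}, and its form for flows is close to \cite{Loe06}. Maximal functions are used to control trajectories as in \cite{CD08}. Sobolev regularity of flows with exponentially integrable gradient is studied in \cite{ANS23}, and uniqueness by Lagrangian coordinates in \cite{DM12}. Propagating compactness through an inequality for the defect goes back to Lions \cite{Lio98}, see also \cite{Mas13}. Our notion of convergence is that of \cite{BMW94}, in the unfolded form of \cite{NV18}. The new ingredient is to treat the projection onto gradients as an unknown of the evolution and to propagate its strong convergence.

\section{Strategy of the proof and preliminaries}

\subsection{Strategy of proof}

Since $\Sigma$ is bounded, $\|\nabla(u-u^\infty)\|_{L^p}\ls p$, whatever the arrangement of the particles. Both proofs start from this estimate.

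In Section~\ref{sec:dipole} we attach a moving ball to each particle. A maximal function estimate shows that most balls remain isolated. We then compare $u$ with the sum of the dipoles of the isolated balls. Because $5|eu^\infty|$ is strictly below the threshold, the comparison controls the strain rate inside these balls in $L^1$. This shows that the particles stay close to their balls, and a duality argument identifies their stress.

In Section~\ref{sec:hom} we write all solutions on the common space $\R^3\times\Omega$. There the parameter $\eps$ enters essentially only through a projection $\Pi^\eps(t)$, which converges strongly at $t=0$. A div-curl identity bounds the difference of two velocity gradients in terms of the relative deformation of the two solutions, with the loss of one logarithm. Osgood's lemma gives strong convergence on a time interval of fixed length. At its end the projections converge again, so the argument can be repeated.

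\subsection{Notation}

We write $a\ls b$ for $a\le Cb$, where $C$ does not depend on $N$, $\phi$ or $\eps$, and $\|\cdot\|_p$ for $L^p$ norms. We use $(\nabla u)_{jk}=\partial_ku_j$. The subscript $\sigma$ indicates divergence-free fields, and $\cM$ is the Hardy--Littlewood maximal operator.

We use the following classical facts, see \cite{Ste70}. A smooth Fourier multiplier which is homogeneous of degree zero is bounded on $L^p$ for $1<p<\infty$, with norm $O(p)$ for $p\ge2$. The operator $\cM$ is bounded on $L^p$ uniformly in $p\ge2$. Sobolev functions satisfy, for almost all $x,y$,
\begin{equation}\label{eq:maxineq}
|w(x)-w(y)|\ls|x-y|\big(\cM\nabla w(x)+\cM\nabla w(y)\big).
\end{equation}
The kernel of $K$ is $O(|x|^{-2})$. Hence $K:L^r\to L^q$ is bounded for $\frac1r=\frac1q+\frac13$ and $\frac32<q<\infty$. On functions supported in a fixed ball, $K$ is bounded from $L^r$ to $L^\infty$ for $r>3$, and compact from $L^2$ to $L^2(\R^3)$.

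\subsection{Weak formulation of the problem}\label{ss:weak}

If $|\Sigma|\le\sigma_*$ and $\Sigma$ vanishes outside a set of measure $V$, then $v=K\Sigma$ satisfies
\begin{equation}\label{eq:apriori}
\|v\|_2+\|v\|_\infty\le M,\qquad \|\nabla v\|_p\le C\sigma_*pV^{1/p}\le Mp\quad(p\ge2),
\end{equation}
with $M=M(\sigma_*,V)$. Let $\cC$ be the set of $v\in L^2(0,T;\dot H^1_\sigma)$ with $\|v\|_2+\|v\|_\infty\le M$ and $\|\nabla v\|_p\le Mp$ for all $p\ge2$ and almost all $t$. This set is convex and weakly compact.

By Morrey's inequality the fields in $\cC$ are uniformly log-Lipschitz. So $u^\infty+v$ has a unique flow $X_t$, which consists of measure-preserving homeomorphisms. The maps $X_t^{\pm1}$ are locally equicontinuous, and $X_t-X_t^\infty$ is bounded in $L^2\cap L^\infty$. If $v_n\rightharpoonup v$ in $\cC$, the flows and their inverses converge locally uniformly, by the Arzel\`a--Ascoli theorem and uniqueness of trajectories. It follows that $Z\circ X_{n,t}^{-1}\to Z\circ X_t^{-1}$ in $L^p$ for every $Z\in L^p$, $p<\infty$.

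A \emph{solution} of \eqref{eq:s1}--\eqref{eq:s3} is a field $u=u^\infty+v$ with $v\in\cC$ such that, for every $t$,
\[
\chi(t)=\chi_0\circ X_t^{-1},\qquad v(t)=K\Sigma(t),\qquad \Sigma(t)=\chi(t)\cS(eu(t)).
\]

\begin{lemma}\label{lem:exist}
(i) For $\cS$ as in either theorem and every $\chi_0$ with bounded support there is a solution.

(ii) For every bounded measurable $\Sigma(t,a)$ with bounded support there is $v\in\cC$ whose flow satisfies $v=K(\Sigma\circ X_t^{-1})$ for almost all $t$.
\end{lemma}

\begin{proof}
For given $\chi$ and $u^\infty$, the equation $v=K(\chi\cS(eu^\infty+ev))$ has a unique solution. This follows from the theory of monotone operators, or for $\cS_0$ by minimizing $\int|ev|^2+\sigma_*\chi|eu^\infty+ev|$. For two sets of data, monotonicity gives
\[
\|\nabla(v_1-v_2)\|_2^2=-\int(\Sigma_1-\Sigma_2):e(v_1-v_2)\ls\int|\chi_1-\chi_2||e(v_1-v_2)|+\int\chi_1|e(u_1^\infty-u_2^\infty)| .
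\]
So $v$ depends continuously on $\chi\in L^1$ and on $t$. The map that sends $v\in\cC$ to the solution with $\chi=\chi_0\circ X_t^{-1}$ is therefore a weakly continuous map of $\cC$ into itself. The Schauder--Tychonoff theorem proves (i). The same argument proves (ii).
\end{proof}

\section{The dipole approximation}\label{sec:dipole}

In this section we prove Theorem~\ref{thm:einstein}. We drop the index $N$, take $\phi$ small and $N$ large, and write $o(1)$ for quantities that vanish as $N\to\infty$. Fix $p\in(1,2]$ and set
\[
L=\phi^{-1/6}\ge4,\qquad \eta=\phi^{1/(2p)}+\kappa .
\]

\subsection{Most particles remain isolated}

Let $P_i(t)=X_t(B_R(c_i^0))$ be the $i$th particle and $P=\bigcup_iP_i$. We define balls $B_i(t)=B_R(c_i(t))$ by
\[
\dot c_i=\fint_{B_i}u\,dx,\qquad c_i(0)=c_i^0 .
\]
Let $I$ be the set of indices $i$ such that $|c_i(t)-c_j(t)|>LR$ for all $j\ne i$ and all $t\le T$.

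\begin{lemma}\label{lem:isolated}
We have $N-\#I\ls N\phi^{1/2}$.
\end{lemma}

\begin{proof}
Call $i$ \emph{active} at time $t$ if the inequality in the definition of $I$ holds up to time $t$. Put
\[
\Lambda_i(t)=\sup_{s\ge LR}\Big(\fint_{B_s(c_i)}|\nabla v|^4\Big)^{1/4}.
\]
For active $i$ and any $j\ne i$, Morrey's inequality on the ball of radius $2|c_i-c_j|$ around $c_i$ gives
\begin{equation}\label{eq:relvel}
|\dot c_i-\dot c_j|\le C_1(1+\Lambda_i)|c_i-c_j| .
\end{equation}
The balls $B_{LR/2}(c_i)$ with active $i$ are disjoint, and on each of them $\Lambda_i^4\le8\cM(|\nabla v|^4)$. By \eqref{eq:apriori},
\[
\sum_{i\text{ active}}\Lambda_i^8\ls(LR)^{-3}\|\nabla v\|_8^8\ls(LR)^{-3}\phi\ls NL^{-3}.
\]
By the inequalities of H\"older and Chebyshev, all but $CNL^{-3}$ indices satisfy $\int_0^T\Lambda_i\one_{\{i\text{ active}\}}\,dt\le1$. By \eqref{eq:relvel}, such an index belongs to $I$ if its initial distance to all other centres is at least $2e^{C_1(T+1)}LR$. Assumption \eqref{a2} now gives $N-\#I\ls N(L^{-3}+\phi L^3)$.
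\end{proof}

\subsection{The dipoles of the isolated balls}

Let $\cB=\bigcup_{i\in I}B_i$. For a bounded Lipschitz field $D$ of symmetric trace-free matrices, put
\[
D^N=5\sum_{i\in I}D(c_i)\one_{B_i}.
\]
If $E$ is a constant matrix of this type and $B$ is a ball, then
\begin{equation}\label{eq:eshelby}
\nabla K(5E\one_B)=-E\quad\text{in }B .
\end{equation}
Indeed, $K(5E\one_B)$ is Einstein's dipole, see also \cite{Esh57}.

\begin{lemma}\label{lem:dipole}
For all $t$ we have $\int_\cB|D+eKD^N|\ls\phi^{1+1/(2p)}\|D\|_\infty+\phi R\|\nabla D\|_\infty$.
\end{lemma}

\begin{proof}
Let $\|D\|_\infty=1$ and $d_i=K(5D(c_i)\one_{B_i})$. The field $w_i=KD^N-d_i$ solves the homogeneous Stokes equation in $B_{LR/2}(c_i)$. Its gradient is biharmonic there, so
\[
\int_{B_i}|\nabla w_i|^p\ls L^{-3}\int_{B_{LR/2}(c_i)}|\nabla w_i|^p .
\]
The larger balls are disjoint. Hence
\[
\sum_{i\in I}\int_{B_i}|\nabla w_i|^p\ls L^{-3}\Big(\|\nabla KD^N\|_p^p+\sum_{i\in I}\|\nabla d_i\|_p^p\Big)\ls L^{-3}\phi .
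\]
By \eqref{eq:eshelby}, $D+eKD^N=D-D(c_i)+ew_i$ in $B_i$. H\"older's inequality concludes the proof.
\end{proof}

We compare $u$ with the dipole approximation
\[
\tilde u=u^\infty+K\tilde\Sigma,\qquad \tilde\Sigma=(eu^\infty)^N .
\]
By Lemma~\ref{lem:dipole}, $\int_\cB|e\tilde u|\ls\phi\eta$ for large $N$. Let $m(t)=|P(t)\,\triangle\,\cB(t)|$.

\begin{lemma}\label{lem:shape}
For all $t\le T$ we have $m(t)+\int_\cB|eu|\ls\phi\eta$.
\end{lemma}

\begin{proof}
\textbf{Part 1:} The difference $z=u-\tilde u=K(\Sigma-\tilde\Sigma)$ satisfies
\[
\|\nabla z\|_2^2=-\int(\Sigma-\tilde\Sigma):ez .
\]
Let $c=\sigma_*-5\|eu^\infty\|_\infty>0$. In $P$ we have $\Sigma:eu\ge\sigma_*(|eu|-\kappa)$. Hence, in $P\cap\cB$,
\[
-(\Sigma-\tilde\Sigma):ez\le-c|eu|+\sigma_*\kappa+2\sigma_*|e\tilde u| .
\]
In $P\triangle\cB$ the same expression is at most $\sigma_*|ez|$, and elsewhere it vanishes. In $\cB\setminus P$ we also use $|eu|\le|e\tilde u|+|ez|$. Since $\int_{P\triangle\cB}|ez|\le m^{1/2}\|\nabla z\|_2$, Young's inequality gives
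\begin{equation}\label{eq:relen}
\|\nabla z\|_2^2+\int_\cB|eu|\ls m+\phi\eta .
\end{equation}

\textbf{Part 2:} We test the transport equation for $\one_{P_i}$ with radial approximations of $\one_{B_i}$. Since $u$ is continuous, this yields
\[
|P_i(t)\setminus B_i(t)|\le\int_0^t\int_{\partial B_i}|(u-\dot c_i)\cdot n|\,dS\,ds .
\]
By the Korn--Poincar\'e and trace inequalities in $L^1$ \cite[Chapter II]{Tem85}, there is a rigid motion $r$ with the same mean as $u$ over $B_i$ such that
\[
\|u-r\|_{L^1(\partial B_i)}\le C\|eu\|_{L^1(B_i)}.
\]
The constant is invariant under scaling. The field $r-\dot c_i$ is a rotation about $c_i$, so it is tangential to $\partial B_i$. Since $|P_i|=|B_i|$, Lemma~\ref{lem:isolated} gives
\[
m(t)\le2\sum_{i\in I}|P_i\setminus B_i|+\sum_{i\notin I}|P_i|\ls\int_0^t\int_\cB|eu|\,dx\,ds+\phi^{3/2}.
\]
We conclude by \eqref{eq:relen} and Gronwall's inequality.
\end{proof}

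\subsection{Passage to the Stokes equation with Einstein's viscosity}

For $\kappa=0$ the stress inside a rigid region is not unique. Its averages, however, are controlled by duality.

\begin{lemma}\label{lem:stress}
For every $t$ and every Lipschitz field $D$ as above with $\|D\|_\infty\le1$,
\[
\Big|\int(\Sigma-5\chi\,eu^\infty):D\Big|\ls\phi\eta^{1/p}+o(1).
\]
\end{lemma}

\begin{proof}
The form $\int\Sigma_1:eK\Sigma_2=-\int\nabla K\Sigma_1:\nabla K\Sigma_2$ is symmetric. Therefore
\[
\int(\Sigma-\tilde\Sigma):D=\int(\Sigma-\tilde\Sigma):(D+eKD^N)-\int D^N:(eu-e\tilde u).
\]
By Lemmas~\ref{lem:dipole} and~\ref{lem:shape}, the last integral and the part of the previous one over $\cB$ are $O(\phi\eta)+o(1)$. With $p'$ the dual exponent, the part over $P\setminus\cB$ is bounded by
\[
C\big(m+m^{1/p}\|\nabla KD^N\|_{p'}\big)\ls m+m^{1/p}\phi^{1/p'}\ls\phi\eta^{1/p}.
\]
Finally, $\|\tilde\Sigma-5\chi\,eu^\infty\|_1\ls m+\phi R$.
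\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:einstein}]
Fix $t$ and pass to a subsequence that realizes the upper limit. We may assume that the flows and their inverses converge locally uniformly, to $\bar X^{\pm1}$, and that $\Sigma^N(t)\rightharpoonup\bar\Sigma$ weakly*. All stresses are supported in a fixed ball, so $v^N(t)\to K\bar\Sigma$ in $L^q(\R^3)$.

By \eqref{a1}, $\chi^N(s)\rightharpoonup\phi\rho_0\circ\bar X_s^{-1}$ for every $s$. Every weak* limit point of $\Sigma^N(s)$ is therefore $O(\phi)$ in $L^\infty$, and $\limsup_N\|v^N(s)\|_\infty\ls\phi$. Gronwall's inequality gives $|\bar X_t^{-1}-(X_t^\infty)^{-1}|\ls\phi$. Since $\rho_0$ is Lipschitz,
\[
\phi\rho_0\circ\bar X_t^{-1}=\phi\rho(t)+O(\phi^2).
\]
Put $Z=\bar\Sigma-5\phi\rho\,eu^\infty$. Then $\|Z\|_\infty\ls\phi$. By Lemma~\ref{lem:stress} and duality, $\|Z\|_1\ls\phi(\phi^{1/2}+\kappa)^{1/p^2}$.

Let $\frac1r=\frac1q+\frac13$ if $q<\infty$, and take $r>3$ close to $3$ if $q=\infty$. Interpolation gives
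\[
\|KZ\|_q\ls\|Z\|_r\ls\phi(\phi^{1/2}+\kappa)^{1/(p^2r)} .
\]
The exponent exceeds $\gamma$ if $p$ is close to $1$.

It remains to note that $u_E-u^\infty=K(5\phi\rho\,eu_E)$. For small $\phi$ a Neumann series gives $\|\nabla(u_E-u^\infty)\|_r\ls\phi$. Hence $u_E=u^\infty+K(5\phi\rho\,eu^\infty)+O(\phi^2)$ in $L^q$.
\end{proof}

\section{Homogenization}\label{sec:hom}

From now on $\cS$ is Lipschitz continuous. Constants may depend on $\cS$, $T$, $u^\infty$ and $R_0$. We put
\[
\theta(s)=s\big(1+\log_+(1/s)\big).
\]
Call a field $P$ \emph{tame} if $|P|\le C+P'$ with $\|P'\|_p\le Cp$ for all $p\ge2$. If $P$ is tame and $H$ is bounded in $L^2\cap L^4$, then
\begin{equation}\label{eq:yud}
\big\||H||P|\big\|_2\ls\theta(\|H\|_2).
\end{equation}
This follows from $\||H|P'\|_2\le\|H\|_2^{1-4/p}\|H\|_4^{4/p}\|P'\|_p$ with $p=4+\log_+(1/\|H\|_2)$.

We use Osgood's lemma in the following form. If $d\ge0$ is bounded and nondecreasing, $d(t_0)=0$, and
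\begin{equation}\label{eq:osgood}
d(t')-d(t)\le C(t'-t)\,\theta(d(t'))\qquad\text{for all }t_0\le t\le t',
\end{equation}
then $d\equiv0$. Indeed, $d$ is Lipschitz continuous, $d'\le C\theta(d)$, and $\int_0ds/\theta(s)=\infty$.

\subsection{Transported projections}

Let $A(t)$ be tame, uniformly in $t$, say $|A|\le M+Y$ with $\|Y(t)\|_p\le Mp$. Put $g=\exp|\int_s^tY|-1$. For $|t-s|\le h$ we have $\|g\|_p\le\sum_{k\ge1}(hMkp)^k/k!$. Hence there is $h=h(M)>0$ such that
\begin{equation}\label{eq:F}
|F(t,s)|\ls1+g,\qquad\|g\|_p\le1\quad\text{for }2\le p\le16\text{ and }|t-s|\le h .
\end{equation}
In particular, $F(t,s)$ and its inverse $F(s,t)$ map $L^2\cap L^4$ into $L^2$. We always take $h$ so small that both \eqref{eq:transport} and \eqref{eq:F} apply.

\begin{lemma}\label{lem:proj}
Let $\Pi$ be transported by a tame field $A$. Let $|t-s|\le h$ and $F=F(t,s)$.

(i) If $Q\in\Ker\Pi(t)\cap L^4$, then $F^{-1}Q\in\Ker\Pi(s)$.

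(ii) For $Z\in L^2\cap L^4$, the field $P=\Pi(t)Z$ is the only element of $L^2\cap L^4$ with
\begin{equation}\label{eq:char}
F^TP\in\Ran\Pi(s),\qquad F^{-1}(Z-P)\in\Ker\Pi(s).
\end{equation}

(iii) Let $\Pi^n$ be transported by $A^n$, with constants independent of $n$. If $A^n-A\to0$ in $L^2((s,t)\times\fX)$ for some tame $A$, and $\Pi^n(s)$ converges strongly, then $\Pi^n(t)$ converges strongly.
\end{lemma}

\begin{proof}
By \eqref{eq:riesz}, $\Ran\Pi(s)\cap L^4$ is dense in $\Ran\Pi(s)$. For $P$ in this set, \eqref{eq:transport} gives $\int F^{-1}Q\cdot P=\int Q\cdot F(s,t)^TP=0$. This proves (i), and hence \eqref{eq:char}. The difference $P'$ of two solutions of \eqref{eq:char} satisfies
\[
\|P'\|_2^2=\int F^TP'\cdot F^{-1}P'=0 .
\]
This proves (ii).

For (iii), let $\Pi(s)$ be the limit of $\Pi^n(s)$. Weak limits of elements of $\Ran\Pi^n(s)$ lie in $\Ran\Pi(s)$, and the same holds for the kernels. Moreover, $F^n\to F$ in measure, with the bound \eqref{eq:F}. So every weak limit point $P$ of $P^n=\Pi^n(t)Z$ solves \eqref{eq:char}, and is therefore unique. By \eqref{eq:char}, $\int P\cdot(Z-P)=0$. Thus $\|P^n\|_2^2=\int P^n\cdot Z\to\|P\|_2^2$, and the convergence is strong.
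\end{proof}

\begin{lemma}\label{lem:euclid}
Let $v\in\cC$, let $X$ be the flow of $u=u^\infty+v$, and let $A=\nabla u\circ X$. Then the projections $\Pi(t)Z=\big(\Pi^{\R^3}(Z\circ X_t^{-1})\big)\circ X_t$ are transported by $A$, with $h$ depending only on $M$ and $u^\infty$.
\end{lemma}

\begin{proof}
After a measure-preserving change of variables we may take $s=0$. Let $X_n$ and $F_n$ correspond to spatial mollifications of $v$. For $w\in C_c^\infty$ the chain rule gives $F_n^T(\nabla w\circ X_{n,t})=\nabla(w\circ X_{n,t})$. The flows preserve measure and converge locally uniformly, so $\nabla u_n\circ X_n\to A$ in $L^2_{\rm loc}$. By \eqref{eq:F}, the left-hand side converges in $L^2$ to $F^T(\nabla w\circ X_t)$, which is therefore a gradient. Finally, the fields $\nabla w$ are dense among the gradients in $L^2\cap L^4$.
\end{proof}

\subsection{Two stability estimates}

The first estimate concerns positions. It holds both in $L^2(\R^3)$ and, for random data, in $L^2(\R^3\times\Omega)$.

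\begin{lemma}\label{lem:flow}
For $i=1,2$ let $\Sigma_i(t,a)$ be bounded by $\sigma_*$ and supported in $|a|\le R_0$. Let $X_i$ be the flow of $u_i=u^\infty+K(\Sigma_i\circ X_i^{-1})$. Put $b=\|K((\Sigma_1-\Sigma_2)\circ X_2^{-1})\|_2$. Then $b\ls\|\Sigma_1-\Sigma_2\|_2$, and
\[
\|u_1-u_2\|_2\ls\|X_1-X_2\|_2+b,\qquad \|\partial_t(X_1-X_2)\|_2\ls\theta(\|X_1-X_2\|_2)+b .
\]
\end{lemma}

\begin{proof}
The bound on $b$ follows from $K:L^{6/5}\to L^2$. Let $w\in C_c^\infty$ and $\psi=\Phi*w$, so that $\|\nabla^2\psi\|_2\ls\|w\|_2$. By \eqref{eq:maxineq},
\[
\Big|\int w\cdot K\big(\Sigma_1\circ X_1^{-1}-\Sigma_1\circ X_2^{-1}\big)\Big|=\Big|\int\Sigma_1:(\nabla\psi\circ X_1-\nabla\psi\circ X_2)\Big|\ls\|X_1-X_2\|_2\|w\|_2 .
\]
This gives the first inequality. For the second one, write
\[
\partial_t(X_1-X_2)=(u_1-u_2)\circ X_1+(u_2\circ X_1-u_2\circ X_2).
\]
By \eqref{eq:maxineq} and \eqref{eq:apriori}, the last term is bounded by $|X_1-X_2|$ times a tame function. Now apply \eqref{eq:yud}.
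\end{proof}

The second estimate concerns velocity gradients. Let $\fX$ be $\R^3$ or $\R^3\times\Omega$. A \emph{state} is a tuple $(\chi,X,A,\Pi)$ on $\fX$ with the following properties. The function $\chi$ does not depend on time, takes values in $\{0,1\}$ and vanishes for $|a|>R_0$. The difference $X_t-X^\infty_t$ is bounded in $L^2\cap L^\infty$. The family $\Pi$ is transported by $A$, and
\begin{equation}\label{eq:state}
A=\nabla u^\infty(t,X_t)+Y,\qquad Y=-\cT(\Pi(t))\Sigma,\qquad\Sigma=\chi\cS(\sym A).
\end{equation}
By \eqref{eq:riesz}, $A$ is tame. By Lemma~\ref{lem:euclid}, every solution of \eqref{eq:s1}--\eqref{eq:s3} defines a state, with $\chi=\chi_0$ and $A=\nabla u\circ X$.

Consider two states on $[t_0,t_0+h]$, and write $\delta Z=Z_1-Z_2$ for their differences. Put
\[
F_i=F_i(t,t_0),\qquad G=F_2F_1^{-1},\qquad \beta(t)=\|G-\Id\|_2+\|G^{-1}-\Id\|_2 .
\]
It is essential to use the relative deformation $G$. Multiplying $F_1-F_2$ by the unbounded field $F_1^{-1}$ would cost a power instead of a logarithm.

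\begin{prop}\label{prop:stab}
Let $J=[t,t']\subset[t_0,t_0+h]$ and $d=\sup_J(\beta+\|\delta X\|_2)$. Then
\begin{align}
\sup_J\beta&\le\beta(t)+C|J|\theta(d)+C\int_J\|\delta A\|_2\,ds,\label{eq:beta}\\
\int_J\|\delta A\|_2^2\,ds&\ls|J|\big(\theta(d)^2+\|\delta\chi\|_2^2\big)+r(J).\label{eq:deltaA}
\end{align}
Here $r(J)$ is a finite sum of terms $|\int_J\int_\fX\hat P_i\cdot\hat Q_j|$ with $i\ne j$. The fields $\hat P_i(s)\in\Ran\Pi_i(t_0)$ and $\hat Q_i(s)\in\Ker\Pi_i(t_0)$ are bounded in $L^2(\fX)$, and they depend only on the state $i$ and on $t_0$. In particular, $r(J)=0$ if $\Pi_1(t_0)=\Pi_2(t_0)$.
\end{prop}

\begin{proof}
\textbf{Part 1:} By \eqref{eq:state}, $\delta A$ is bounded in $L^p$ for $2\le p\le16$. Duhamel's formula gives, at any time $s$,
\[
G(s)-\Id=-\int_{t_0}^sF_1(s,s')\,\delta A(s')\,F_2(s',t_0)\,ds'\;F_1(t_0,s).
\]
By \eqref{eq:F} and H\"older's inequality, $H=G-\Id$ is bounded in $L^2\cap L^4$. It solves
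\[
\partial_tH=-\delta A+A_2H-HA_1 .
\]
The same holds for $G^{-1}-\Id$ with the indices exchanged. Now \eqref{eq:beta} follows from \eqref{eq:yud}.

\textbf{Part 2:} In the rest of the proof, norms and integrals are taken over $J\times\fX$, and $\vartheta=|J|^{1/2}\theta(d)$. Let $P_i(s)\in\Ran\Pi_i(s)$ and $Q_i(s)\in\Ker\Pi_i(s)$ be vector fields whose $L^p(\fX)$ norms are $O(p)$. By \eqref{eq:transport} and Lemma~\ref{lem:proj},
\[
\hat P_i=F_i^TP_i\in\Ran\Pi_i(t_0),\qquad \hat Q_i=F_i^{-1}Q_i\in\Ker\Pi_i(t_0).
\]
We have the pointwise identity
\[
\delta\hat P\cdot\delta\hat Q=\big(\delta P-(G^T-\Id)P_2\big)\cdot\big(\delta Q-(G^{-1}-\Id)Q_2\big).
\]
Since $\int\hat P_i\cdot\hat Q_i=0$, the integral of the left-hand side equals $-\int(\hat P_1\cdot\hat Q_2+\hat P_2\cdot\hat Q_1)$. By \eqref{eq:yud},
\begin{equation}\label{eq:divcurl}
\Big|\int\delta P\cdot\delta Q\Big|\ls\vartheta\big(\|\delta P\|_2+\|\delta Q\|_2+\vartheta\big)+r(J).
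\end{equation}
This is the div-curl estimate on which the proof rests.

\textbf{Part 3:} For each state put $S=\Sigma(\Id-\Pi)$ and $W=\Pi\Sigma\Pi$. Then
\[
\Sigma=\Sigma\Pi+S,\qquad Y+\Sigma=S+W .
\]
The rows of $\Sigma\Pi$ and $Y$ and the columns of $W$ lie in $\Ran\Pi$. The rows of $S$ and the columns of $Y$ lie in $\Ker\Pi$. By \eqref{eq:riesz}, all these fields have $L^p$ norms $O(p)$.

We first apply \eqref{eq:divcurl} to the rows of $\Sigma\Pi$ and $S$. Expanding $\|\delta\Sigma\|_2^2$ and using Young's inequality gives
\[
\|\delta S\|_2^2\ls\|\delta\Sigma\|_2^2+\vartheta^2+r(J).
\]
Next we apply \eqref{eq:divcurl} to the rows of $Y$ and $S$, and to the columns of $W$ and $Y$. Since $\delta W=\delta Y+\delta\Sigma-\delta S$, we obtain
\begin{equation}\label{eq:energy}
\|\delta Y\|_2^2+\int\delta Y:\delta\Sigma=\int\delta Y:(\delta S+\delta W)\ls\vartheta\big(\|\delta Y\|_2+\|\delta\Sigma\|_2+\vartheta\big)+r(J).
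\end{equation}
We have $|\delta A-\delta Y|\ls|\delta X|$. Since $\cS$ is Lipschitz continuous and monotone, it follows that pointwise
\[
|\delta\Sigma|\ls|\delta Y|+|\delta X|+|\delta\chi|,\qquad \delta Y:\delta\Sigma\ge-C(|\delta X|+|\delta\chi|)(|\delta Y|+|\delta X|).
\]
We insert these bounds into \eqref{eq:energy}. Young's inequality gives \eqref{eq:deltaA}.
\end{proof}

\begin{cor}\label{cor:unique}
Problem \eqref{eq:s1}--\eqref{eq:s3} and the effective problem each have at most one solution.
\end{cor}

\begin{proof}
We first show that an effective solution defines a state. Let $\bar A=\nabla\bar u\circ\bar X$, let $\bar F$ be its propagator, and let $\bar\Pi$ be the projection of Lemma~\ref{lem:euclid} for $\bar X$. Put $\Pi=\bar\Pi\E+\Pi'$. This is a Riesz projection with $\cT(\Pi)=\cT(\bar\Pi)\E+\cT(\Pi')$. So \eqref{eq:macro} and \eqref{eq:cell} give \eqref{eq:state}.

It remains to check \eqref{eq:transport} for deterministic $P\in\Ran\bar\Pi(t)\cap L^4$. By Lemma~\ref{lem:euclid}, $\bar F(t,s)^TP\in\Ran\bar\Pi(s)$. Moreover,
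\[
(F-\bar F)(t,s)^TP=\int_s^t\big[(A-\bar A)(s')F(s',s)\big]^T\,\bar F(t,s')^TP\,ds' .
\]
The rows of $(A-\bar A)(s')$ lie in $\Ran\Pi'(s')$, so the rows of the bracket lie in $\Ran\Pi'(s)$. The integrand is a combination of these rows with coefficients that depend only on $a$. It is bounded in $L^2$ by \eqref{eq:F}. Hence it lies in $\Ran\Pi'(s)$, and \eqref{eq:transport} follows.

Now take two solutions of either problem whose flows and projections agree at time $t_0$. Then $\delta\chi=0$ and $r(J)=0$. By Proposition~\ref{prop:stab} and Lemma~\ref{lem:flow}, the function $d(t)=\sup_{[t_0,t]}\beta+\sup_{[t_0,t]}\|\delta X\|_2$ satisfies \eqref{eq:osgood}. So $X$ and $A$ agree on $[t_0,t_0+h]$. By Lemma~\ref{lem:proj}(ii), the projections agree as well. We iterate in steps of length $h$.
\end{proof}

By uniqueness and the compactness in the proof of Lemma~\ref{lem:exist}, the solution of \eqref{eq:s1}--\eqref{eq:s3} depends continuously on $\chi_0\in L^1(B_{R_0})$. In particular, $u^\eps$ and $X^\eps$ are measurable in $\omega$.

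\subsection{Propagation of strong convergence}

Let $\fX=\R^3\times\Omega$. The map $(a,\omega)\mapsto(a,\tau_{-a/\eps}\omega)$ preserves the measure of $\fX$. We compose $\chi_0^\eps$, $X^\eps$ and $\nabla u^\eps\circ X^\eps$ with this map, and we conjugate the projection of Lemma~\ref{lem:euclid} with it. This gives a state on $\fX$, which we denote by
\[
(\hat\chi^\eps,\hat X^\eps,A^\eps,\Pi^\eps),\qquad\Sigma^\eps=\hat\chi^\eps\cS(\sym A^\eps).
\]
Its constants, and the step $h$, do not depend on $\eps$. By \eqref{a3}, $\hat\chi^\eps\to\chi_0$ in $L^2(\fX)$.

\begin{lemma}\label{lem:initial}
(i) $\Pi^\eps(0)\to\Pi^{\R^3}\E+\Pi^\Omega$ strongly.

(ii) Let $Z\in L^2(\fX)$ and let $\mathcal K$ be a compact operator on $L^2(\R^3)$. Then
\[
\E\big\|\mathcal K\big(Z(\cdot,\tau_{\cdot/\eps}\omega)-\E Z\big)\big\|_2^2\to0 .
\]
\end{lemma}

\begin{proof}
In the new variables, translation by $y$ acts as $(a,\omega)\mapsto(a+y,\tau_{y/\eps}\omega)$. Let $\xi$ be the Fourier variable of $a$ and $k$ the spectral variable of $(\tau_y)$. Then $\Pi^\eps(0)$ has the symbol $(\eps\xi+k)\otimes(\eps\xi+k)/|\eps\xi+k|^2$. For $k\ne0$ this tends to $k\otimes k/|k|^2$, and for $k=0$ it equals $\xi\otimes\xi/|\xi|^2$. By ergodicity, the spectral projection on $\{k=0\}$ is $\E$. So (i) follows by dominated convergence.

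For (ii) it suffices, by density, to take $\mathcal K$ of rank one and $Z$ a tensor product. Then (ii) is the mean ergodic theorem.
\end{proof}

\begin{prop}\label{prop:compact}
Every sequence $\eps\to0$ has a subsequence with the following properties. There are a deterministic flow $\bar X$, a field $A$ and projections $\Pi(t)$ such that
\[
\sup_{t\le T}\|\hat X_t^\eps-\bar X_t\|_2\to0,\qquad A^\eps-A\to0\text{ in }L^2((0,T)\times\fX),\qquad\Pi^\eps(t)\to\Pi(t)\text{ strongly for all }t .
\]
The limit $(\chi_0,\bar X,A,\Pi)$ is a state, and $\bar X$ is the flow of the field $\bar u$ in \eqref{eq:macro}.
\end{prop}

\begin{proof}
\textbf{Part 1:} Pass to a subsequence such that $\Sigma^\eps\rightharpoonup\Sigma$ weakly in $L^2((0,T)\times\fX)$. By Lemma~\ref{lem:exist}(ii), there is a deterministic flow $\bar X$ of the field $\bar u=u^\infty+K((\E\Sigma)\circ\bar X^{-1})$.

We apply Lemma~\ref{lem:flow} to $X^\eps$ and $\bar X$. In the original variables, the difference of the two stresses is
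\[
(\Sigma^\eps-\Sigma)(t,a,\tau_{a/\eps}\omega)+\big(\Sigma(t,a,\tau_{a/\eps}\omega)-\E\Sigma(t,a)\big).
\]
The operator $Z\mapsto K((Z\one_{B_{R_0}})\circ\bar X_t^{-1})$ is compact. By Lemma~\ref{lem:initial}(ii) and dominated convergence in $t$, the corresponding term $b=b^\eps$ satisfies, on every interval $J$,
\begin{equation}\label{eq:b}
\|b^\eps\|_{L^2(J)}\ls\|\Sigma^\eps-\Sigma\|_{L^2(J\times\fX)}+o(1).
\end{equation}
Since $\bar X$ is deterministic, $\|X_t^\eps-\bar X_t\|_{L^2(\fX)}=\|\hat X_t^\eps-\bar X_t\|_{L^2(\fX)}$.

\textbf{Part 2:} Suppose that at some time $t_0$ the projections $\Pi^\eps(t_0)$ converge strongly and $\|\hat X_{t_0}^\eps-\bar X_{t_0}\|_2\to0$. By Lemma~\ref{lem:initial}(i) this holds for $t_0=0$. We compare the states with parameters $\eps$ and $\eps'$ on $[t_0,t_0+h]$, and we write $\Lim=\limsup_{\eps\to0}\limsup_{\eps'\to0}$.

Pass to a further subsequence along which the finitely many fields $\hat P^\eps$, $\hat Q^\eps$ of Proposition~\ref{prop:stab} converge weakly in $L^2((t_0,t_0+h)\times\fX)$. For almost all times, their limits $\hat P$, $\hat Q$ lie in the range and in the kernel of $\lim\Pi^\eps(t_0)$, respectively. Hence
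\[
\lim_{\eps\to0}\lim_{\eps'\to0}\int_J\int_\fX\hat P^\eps\cdot\hat Q^{\eps'}=\int_J\int_\fX\hat P\cdot\hat Q=0,
\]
and likewise with $\eps$ and $\eps'$ exchanged in the integrand. Thus $\Lim r(J)=0$ for every $J$.

Define
\[
d(t)=\Lim\sup_{[t_0,t]}\beta+\limsup_{\eps\to0}\sup_{[t_0,t]}\|\hat X^\eps-\bar X\|_2 .
\]
This function is bounded and nondecreasing, and $d(t_0)=0$. For $J=[t,t']$, estimate \eqref{eq:deltaA} gives
\begin{equation}\label{eq:cauchy}
\Lim\|A^\eps-A^{\eps'}\|_{L^2(J\times\fX)}\ls|J|^{1/2}\theta(d(t')).
\end{equation}
By weak lower semicontinuity in $\eps'$ and the Lipschitz continuity of $\cS$, the same bound holds for $\limsup_\eps\|\Sigma^\eps-\Sigma\|_{L^2(J\times\fX)}$. We insert these two bounds into \eqref{eq:beta}, and into \eqref{eq:b} and Lemma~\ref{lem:flow}. This shows that $d$ satisfies \eqref{eq:osgood}. Hence $d\equiv0$ on $[t_0,t_0+h]$.

By \eqref{eq:cauchy}, $A^\eps$ is a Cauchy sequence on this interval. By Lemma~\ref{lem:proj}(iii), $\Pi^\eps(t)$ converges strongly for every $t$ in it. So the hypothesis of Part 2 holds at $t_0+h$, and finitely many steps cover $[0,T]$.

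\textbf{Part 3:} Strong convergence gives $\Sigma=\chi_0\cS(\sym A)$. The properties \eqref{eq:riesz} pass to strong limits, the $L^p$ bound by Fatou's lemma. So does \eqref{eq:state}. Finally, let $P\in\Ran\Pi(t)\cap L^4$. The fields $F^\eps(t,s)^T\Pi^\eps(t)P\in\Ran\Pi^\eps(s)$ converge weakly to $F(t,s)^TP$. This gives \eqref{eq:transport}.
\end{proof}

\subsection{Passage to the effective problem}

It remains to separate the two scales in the limit projection. Let $\bar\Pi$ be the projection of Lemma~\ref{lem:euclid} for the flow $\bar X$.

\begin{lemma}\label{lem:split}
In Proposition~\ref{prop:compact} we have $\Pi=\bar\Pi\E+\Pi'$, where $\Pi'$ has the properties required in Definition~\ref{def:eff}.
\end{lemma}

\begin{proof}
\textbf{Part 1:} Let $Z\in L^2(\R^3)$ be deterministic. The flows preserve measure and converge, so $Z\circ(X_t^\eps)^{-1}\to Z\circ\bar X_t^{-1}$ in $L^2(\fX)$. Applying $\Pi^{\R^3}$ and composing with $X^\eps_t$, we find $\Pi(t)Z=\bar\Pi(t)Z$. By self-adjointness, $\Pi(t)$ commutes with $\E$. Thus $\Pi'=\Pi(\Id-\E)$ is a Riesz projection with trace $\Id-\E$. By Lemma~\ref{lem:initial}(i), $\Pi'(0)=\Pi^\Omega$.

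\textbf{Part 2:} Let $\zeta\in C_c(\R^3)$. Let $Z$ be bounded, with bounded support in $a$ and $\E Z=0$. The Eulerian field that corresponds to $Z$ is
\[
z^\eps=Z(\cdot,\tau_{\cdot/\eps}\omega)\circ(X_t^\eps)^{-1}.
\]
By Lemma~\ref{lem:initial}(ii) and the convergence of the flows, $\E|\int z^\eps\cdot w|^2\to0$ for all $w\in C_c(\R^3)$. Hence $\E\|\mathcal Kz^\eps\|_2^2\to0$ for every compact operator $\mathcal K$.

The commutator of $\Pi^{\R^3}$ with multiplication by a continuous, compactly supported function is compact on $L^2$, see \cite[Lemma 1.7]{Tar90}. We apply this to $\zeta\circ\bar X_t^{-1}$. In the limit, this function may replace $\zeta\circ(X_t^\eps)^{-1}$ as a factor of $z^\eps$ and of $\Pi^{\R^3}z^\eps$, because both fields are bounded in $L^4$. It follows that $\Pi(t)(\zeta Z)=\zeta\,\Pi(t)Z$. By density, $\Pi'(t)$ commutes with multiplication by all bounded functions of $a$.

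\textbf{Part 3:} Let $P\in\Ran\Pi'(t)\cap L^4$ and $F=F(t,s)$. For every $\zeta\in C_c(\R^3)$ we have $\zeta P\in\Ran\Pi(t)$, and so $\zeta F^TP\in\Ran\Pi(s)$. By Part 1, $\zeta\,\E[F^TP]\in\Ran\bar\Pi(s)$. A vector field whose product with every test function is a gradient must vanish. Hence $\E[F^TP]=0$, which means that $F^TP\in\Ran\Pi'(s)$. So $\Pi'$ is transported by $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
The microscopic solutions exist and are unique by Lemma~\ref{lem:exist} and Corollary~\ref{cor:unique}. Consider a limit from Proposition~\ref{prop:compact}. It satisfies \eqref{eq:macro}. By Lemma~\ref{lem:split}, $\cT(\Pi)=\cT(\bar\Pi)\E+\cT(\Pi')$, so \eqref{eq:state} becomes \eqref{eq:cell}. The limit therefore solves the effective problem. By Corollary~\ref{cor:unique} it is unique, and the whole family converges.

This proves the statements on $X^\eps$ and $\nabla u^\eps$. By Lemma~\ref{lem:flow} and \eqref{eq:b}, $u^\eps-\bar u\to0$ in $L^2((0,T)\times\fX)$. Since $\|\nabla(u^\eps-\bar u)\|_{L^4(\R^3)}$ is bounded uniformly in $t$, $\omega$ and $\eps$, interpolation gives the convergence in $L^\infty(\R^3)$.
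\end{proof}

\end{document}
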